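\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\fX{\mathfrak X}
\newcommand\fY{\mathfrak Y}
\newcommand\fW{\mathfrak W}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cZ{\mathcal Z}
\newcommand\Mbar{\overline{\mathcal M}}
\renewcommand\AA{\mathbb A}
\newcommand\CC{\mathbb C}
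\newcommand\GG{\mathbb G}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\bd{\mathbf d}
\newcommand\GW{\mathrm{GW}}
\newcommand\vir{\mathrm{vir}}
\newcommand\aff{\mathrm{aff}}
\newcommand\red{\mathrm{red}}
\newcommand\ev{\mathrm{ev}}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\rk{rk}
\DeclareMathOperator\ch{ch}

\begin{document}

\title{Gromov--Witten theory generates all\\algebraic curve enumeration theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every curve enumeration theory valued in algebraic cycles is, on any bounded collection of targets and degrees, a finite linear combination of Gromov--Witten theories.
This holds for targets of any dimension, in any virtual dimension, with no hypothesis on the canonical bundle, and modulo rational equivalence on the Chow variety.
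It extends to this generality the algebraic form of Pardon's theorem, which treats semi-Fano cycles in threefolds in virtual dimension zero.
The main ingredients are a generic transversality theorem for formal neighborhoods of curves and a gluing construction which controls all singular curves at once.
\end{abstract}

\section{Introduction}

Pandharipande and Thomas \cite{PT} suggested that all reasonable ways of counting curves in a threefold carry the same information.
Pardon \cite{Pardon} turned a large part of this expectation into a theorem.
He considered arbitrary systems of homology classes on spaces of 1-cycles which are compatible with deforming and shrinking the target, and he proved that such a system is determined by its values on local curves \cite[Theorem 1.2]{Pardon}.
The MNOP conjecture \cite{MNOP} for threefolds with nef anti-canonical bundle is a consequence.

Pardon's theorem has three restrictions.
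The target must be a threefold, the classes must lie in the virtual dimension, and the cycles must be semi-Fano, meaning that $c_1$ is non-negative on each component.
All three enter through a dimension count, which goes back to Ionel--Parker \cite{IP} and which ensures that only smooth curves contribute.
Pardon asks for an analogue of his theorem without the last restriction \cite[\S1.2]{Pardon}.
Since then, Karpov--Thimm \cite{KT} have treated Calabi--Yau fourfolds in the top three degrees, where families of curves and nodal curves already appear, and Behrend \cite{Behrend} has developed an algebraic counterpart for 0-cycles.

We remove all three restrictions for theories whose classes are algebraic cycles.
In this generality local curves no longer determine a theory (Proposition \ref{sharp}).
What survives is the statement that every theory can be expressed in terms of Gromov--Witten theory (Theorem \ref{main}).

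\subsection{Curve enumeration theories}

Fix $n\geq1$.
Chow groups have rational coefficients throughout.
For a smooth quasi-projective family of $n$-folds $X\to B$, let $\cZ(X/B)$ be the Chow variety of nonzero effective 1-cycles with proper support in the fibers.
As in \cite[\S4.2]{MOOP} and \cite{Pardon}, we compare virtual classes by pushing them forward to $\cZ(X/B)$.

Where Pardon uses small open neighborhoods of curves, we use formal neighborhoods.
A \emph{problem} $\cP$ consists of a family of formal $n$-folds $\fX\to B$ whose underlying spaces are curves, together with equations $f=0$ which cut the formal space of cycles down to an algebraic set $Z$.
It is \emph{polarized} if these curves carry an ample line bundle $L$.
A \emph{curve enumeration theory} assigns to each problem a class $V(\cP)\in A_*(Z)$.
There are two axioms: compatibility with base change, and invariance under adding a variable together with an equation which determines it (Definition \ref{theorydef}).
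No moduli space, degeneration formula, or multiplicativity is assumed.
An algebraic family $X\to B$ and a bound on the degree give rise to a problem (Proposition \ref{graph}), so a theory has classes in $A_*(\cZ(X/B))$.

\begin{definition}[Gromov--Witten theories; see also Section \ref{gwsec}]\label{gwdef}
A \emph{type} is a sequence $\tau=(g_i,m_i,k_i)_{i=1}^r$ of triples of integers with $r\geq1$, $g_i\geq0$, and $m_i\geq1$.
Consider $r$-tuples of non-constant stable maps $u_i:D_i\to X_b$, where $D_i$ is connected of genus $g_i$ with $\nu_i$ marked points, and where $u_i$ has Chern number $\deg u_i^*T=k_i$.
Here $T$ is the relative tangent bundle.
Cap the virtual class with a polynomial in the following classes:
\begin{itemize}
\item the classes $\ev_a^*c_j(T)$ and $\ev_a^*c_1(L)$, and functions of the degrees $d_i=\deg u_i^*L$;
\item the pullbacks $\Delta_{ab}$ of the diagonal under $(\ev_a,\ev_b)$;
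\item the cotangent classes $\bar\psi_a$, pulled back from the space in which only the $a$th marked point is kept;
\item Chow classes of $\prod\Mbar_{g_i,\nu_i}$, the product being over those $i$ with $g_i,\nu_i>0$.
\end{itemize}
Now push forward along $(u_i)\mapsto\sum_im_iu_{i*}[D_i]$.
We call the result a \emph{Gromov--Witten theory}.
When there are no marked points and no insertions, we denote it by $\GW_\tau$.
\end{definition}

\subsection{Generation by Gromov--Witten theories}

\begin{theorem}\label{main}
Let $V$ be a curve enumeration theory for $n$-folds.
For every finite collection of polarized problems, there is a finite $\QQ$-linear combination $W$ of Gromov--Witten theories such that $V(\cP)=W(\cP)$ in $A_*(Z)$ for every $\cP$ in the collection.
\end{theorem}

For example, a single formula computes $V$ on curves of bounded degree in all smooth $n$-folds $X\subseteq\PP^N$ of bounded degree, since these form finitely many families over smooth bases.
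Here is the numerical content.

\begin{corollary}\label{numerical}
Let $(X,L)$ and $(X',L')$ be smooth polarized projective $n$-folds.
Suppose a graded ring isomorphism $H^*(X;\QQ)\cong H^*(X';\QQ)$ matches their fundamental classes, Chern classes, and polarizations, as well as all their Gromov--Witten invariants
\[
\int_{[\Mbar_{g,\nu}(X,\beta)]^\vir}\omega\cdot\prod_a\bar\psi_a^{j_a}\ev_a^*\gamma_a,\qquad\omega\in H^*(\Mbar_{g,\nu}),\quad\gamma_a\in H^*(X)
\]
(with $\omega=1$ if $(g,\nu)$ is unstable).
Then it matches the invariants with primary insertions of every curve enumeration theory.
\end{corollary}

Stable pairs on threefolds, twisted by any characteristic class of the virtual tangent bundle, form a theory (Lemma \ref{ptlemma}).
Thus the virtual Euler characteristics, $\chi_y$-genera, and all other virtual Chern numbers of the stable pairs spaces of any projective threefold are determined by its Gromov--Witten invariants in this sense.

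\subsection{Free generation by local curves}

Now let $n=3$.
The dimension count reduces Theorem \ref{main} to a statement about local curves whenever it applies.
Call a cycle $\sum m_iC_i$ \emph{admissible} if the Chern numbers $k_i$ of its components satisfy $(m_i-1)k_i\geq0$.
Semi-Fano cycles and reduced cycles are admissible.
Following \cite{Pardon}, call a type \emph{non-deficient} if $(m_i-1)k_i=0$ for all $i$.
For such a type, $V(x_\tau)\in\QQ$ denotes the equivariant count of cycles of multidegree $(m_i)$ in a disjoint union of local curves of genera $g_i$ and Chern numbers $k_i$ (Section \ref{localsec}).

\begin{theorem}\label{local}
On problems in threefolds all of whose cycles are admissible, every theory of negative virtual codimension vanishes.
In virtual codimension zero there are unique theories $\mathsf e_\tau$, indexed by unordered non-deficient types and almost all zero on any given problem, such that every theory satisfies
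\[
V=\sum_\tau V(x_\tau)\,\mathsf e_\tau.
\]
The numbers $V(x_\tau)$ may be prescribed arbitrarily.
\end{theorem}

This is the dual form of \cite[Theorem 1.2]{Pardon}, with rational equivalence in place of homology.
Combined with the calculations for local curves in \cite{BP,OP,MPT}, it recovers the MNOP correspondence of \cite[Theorem 1.7]{Pardon} for quasi-projective families over smooth bases.
A single double curve of Chern number $-1$ is enough to break Theorem \ref{local}:

\begin{proposition}\label{sharp}
There is a nonzero theory of virtual codimension zero for threefolds which vanishes on every family of disjoint unions of local curves.
\end{proposition}

Our results have two limitations.
First, they concern algebraic cycles with rational coefficients.
Pardon's theorem is integral and includes non-algebraic manifolds, and we do not compute his topological Grothendieck group.
Second, outside the range of Theorem \ref{local} we do not determine the relations among Gromov--Witten theories.
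In particular, Theorem \ref{main} produces a formula for stable pairs on every threefold but does not identify it with the MNOP formula.

\subsection{Transversality and gluing}

The proof has two parts.
The first is an algebraic version of Pardon's generic transversality (Theorem \ref{transversality}).
A formal neighborhood of a curve has no $H^2$, so its deformations are unobstructed.
We deform it formally, algebraize the resulting family of cycles, and return to finite type by Artin approximation.
Pardon's graph trick and his induction on multiplicity are both used here in new forms.

The second part replaces the dimension count.
By induction, $V$ differs from a combination of Gromov--Witten theories by a class supported on the most degenerate cycles in $Z$.
Such a class has no reason to be tautological.
We therefore enlarge the problem by gluing in a model family of curves of the same kind, parameterized by an open subset $U$ of a Quot scheme.
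Since $V$ is defined on the enlarged problem as well, the unknown class must be pulled back from $U$.
The Chow ring of $U$ is tautological by the diagonal argument of Ellingsrud--Str\o mme \cite{ES}.

No classification of curve singularities is needed.
We build every singular curve from its normalization by pinching subschemes of length two, and each pinching contributes one double point class.
The resulting parameter spaces are flagged versions of Ishii's territories, for which see \cite{BGS}.
The principle that loci of singular curves have universal classes is familiar from the work of Kazarian \cite{Kazarian} and Rennemo \cite{Rennemo}.

\section{Background}

We work over $\CC$, and varieties may be disconnected.
A quasi-projective or smooth separated scheme $Y$ has an \emph{affine model} $Y^\aff\to Y$, that is, a torsor under a vector bundle with affine total space (Jouanolou--Thomason \cite[\S4]{Weibel}).
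It has the same Chow groups as $Y$, and every map from an affine scheme to $Y$ lifts to it.
We identify the Chow groups of universally homeomorphic schemes, so the scheme structure on Chow varieties plays no role.
An \emph{\'etale neighborhood} of a closed subset of an affine variety is an affine \'etale map which is an isomorphism over that subset.

\subsection{Formal families}

\begin{definition}
A \emph{formal family} over an affine scheme $B$ of finite type is a formal scheme $\fX\to B$ with two properties.
It is Zariski locally the completion of a smooth $B$-scheme of relative dimension $n$ along a closed subset, and its reduction $X_0$ is projective over $B$ with fibers of dimension $\leq1$ (possibly empty).
We write $\cI$ for the ideal of $X_0$, we put $X_j=V(\cI^{j+1})$, and we write $T$ and $\Omega$ for the relative tangent and cotangent bundles.
A \emph{polarization} is an ample line bundle $L$ on $X_0$.
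\end{definition}

Coherent sheaves on $X_j$ and on $\fX$ have no cohomology in degrees $\geq2$.
Hence $H^1$ is right exact, and $L$ extends to $\fX$.

\begin{lemma}[Thickening]\label{thicken}
Let $\fY$ be a formal family over a closed subscheme $B_0\subseteq B$.
Let $W\to B$ be projective, with fibers of dimension $\leq1$ and of embedding dimension exactly $n$ at every closed point.
Let $W\times_BB_0\hookrightarrow\fY$ be a closed embedding, and suppose the pushout $\fW=W\cup\fY$ has projective reduction.
Then $\fW$ embeds in a formal family over $B$ which has the same reduction and which restricts to $\fY$ over $B_0$.
\end{lemma}

\begin{proof}
We have $\fW\times_BB_0=\fY$, so all fibers of $\fW$ have embedding dimension $n$.
Near any point, $n$ functions whose differentials generate $\Omega_{\fW/B}$ define an unramified map to $\AA^n_B$.
By \cite[IV, 18.4.7]{EGA}, it locally embeds $\fW$ into the completion along $\fW_\red$ of an \'etale $\AA^n_B$-scheme.
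Call this a \emph{chart}.
Any two charts over the same affine open set are isomorphic under $\fW$.
Indeed, formal smoothness gives a map between them, and this map is an isomorphism on reductions and on cotangent spaces.

Let $\cK\subseteq\cI$ be the ideals of $\fW$ and $\fW_\red$ in a chart.
The hypothesis on embedding dimension says that $d\cK\subseteq\cI\Omega$.
Choose charts over a finite affine cover and isomorphisms on the overlaps.
Suppose the cocycle condition holds modulo $\cI^j\cK$, as it does for $j=0$.
An automorphism which is trivial modulo $\cI^j\cK$ is given modulo $\cI^{j+1}\cK$ by a derivation with values in $\cG=\cI^j\cK/\cI^{j+1}\cK$.
Such a derivation kills $\cK$, so the automorphism acts trivially on $\cG$.
The sheaves $\cG$ therefore glue, and the failure of the cocycle condition modulo $\cI^{j+1}\cK$ is a \v Cech 2-cocycle with values in $\mathcal Hom(\Omega_{\fW/B},\cG)$.
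Since $H^2$ vanishes, we can correct the isomorphisms to remove it.
The corrections converge, so the charts glue.
The restriction of the result to $B_0$ contains $\fY$ and has the same reduction and relative dimension, so it equals $\fY$.
\end{proof}

\subsection{Arcs of cycles}

Fix a polarized formal family and a closed subset $Z\subseteq\cZ(X_0/B)$ consisting of cycles of degree $\leq d$.
Then $Z$ is finite over $B$, and we denote its reduced image by $B_Z$.
We write $|z|$ for the reduced support of a cycle $z$.

Let $\Mbar'$ denote stable maps with possibly disconnected domain which are non-constant on every connected component.
Let $M_Z$ be the completion of $\bigcup_j\Mbar'(X_j/B)$ along the inverse image of $Z$.
The maps parameterized by the $j$th infinitesimal neighborhood of $\Mbar'(X_0/B)$ land in $X_j$, so $M_Z$ is a locally noetherian formal Deligne--Mumford stack.
We call such a stack \emph{algebraic} if its ideals of definition are locally nilpotent.
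Equivalently, every map from $\Spf O$ factors through the reduction, where $O=\CC[[t]]$.

\begin{lemma}[Images]\label{image}
Let $u:\cC\to\fY$ be a proper adic map from a formal Deligne--Mumford stack to a noetherian formal scheme over a ring $R$, such that $\cC_\red$ has quasi-projective coarse space.
Let $Y\subseteq\fY$ be defined by the kernel of $\cO_\fY\to u_*\cO_\cC$.
If $\cC\otimes R/I$ is algebraic for an ideal $I$, then so is $Y\otimes R/I$.
\end{lemma}

\begin{proof}
Coarse spaces commute with base change in characteristic zero, so we may assume that $\cC$ is a formal scheme.
Then $Ru_*\cO_\cC$ is bounded and coherent \cite[III, 3.4.2]{EGA}.
By the projection formula, its tensor product with the Koszul complex of $I$ has cohomology killed by an ideal of definition.
On the spectrum of an affine chart, the support of this tensor product is the intersection of the two supports, and it contains $Y\cap V(I)$.
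\end{proof}

An \emph{arc of cycles} over a map $\Spec O\to B$ is an effective 1-cycle on the generic fiber of a projective $O$-scheme whose $t$-adic completion is embedded in $\fX\mathbin{\hat\times}_B\Spf O$.
We freely replace $O$ by finite extensions.
An arc has a \emph{limit}, given by specialization, and it \emph{lies in $Z$} if its generic cycle is a point of $Z$.
By Lemma \ref{image} and Grothendieck's algebraization theorem, a map $\Spf O\to M_Z$ defines an arc with limit in $Z$.

\begin{lemma}[Boundedness]\label{bounded}
There is an integer $c\geq0$ such that every one-dimensional subscheme $C$ of degree $\leq d$ in a fiber of $\fX$ has $\chi(\cO_C)\geq-c$.
If also $\chi(\cO_C)\leq d$, then $C\subseteq X_{2d+c}$.
\end{lemma}

\begin{proof}
The quotient of $\cO_C$ by its maximal subsheaf of finite length is killed by $\cI^d$.
Its $h^1$ is thus at most that of a fiber of $X_d$, which is bounded by some $c$.
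If $\chi(\cO_C)\leq d$, the subsheaf has length $\leq d+c$ and so is killed by $\cI^{d+c}$.
\end{proof}

In particular, the components of an arc with limit in $Z$ have genus $\leq c+1$.
Let $M_Z^\flat\subseteq M_Z$ be the noetherian open and closed substack where all connected components of the domain have genus $\leq c+1$.
By stable reduction, every arc with limit in $Z$ comes from $M_Z^\flat$.

\subsection{Integrals over cycles}

A class $\eta\in H^1(\fX,\Omega)$ defines a function $\int\eta$ on $M_Z$: pull it back to the domain curve, map to $H^1$ of the dualizing sheaf, and take the trace.
On an arc with generic cycle $\sum m_iC_i$, this function equals $\sum m_i\int_{\tilde C_i}\eta$, where $\tilde C_i$ is the normalization.

\begin{lemma}[Separation]\label{separation}
There are finitely many classes $\eta_1,\ldots,\eta_N$ with the following property.
Two arcs over the same map $\Spec O\to B$, with limits in $Z$, are equal if each $\eta_a$ has the same integral over both.
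\end{lemma}

\begin{proof}
On the noetherian stack $M_Z^\flat\times_BM_Z^\flat$, the differences between the two pullbacks of the functions $\int\eta$ generate an ideal.
Choose $\eta_1,\ldots,\eta_N$ whose differences generate it.
Our two arcs then have the same integrals for every $\eta$.
Let $Y\to\Spec O$ be the closure of the union of their supports.
By right exactness, $H^1(\fX,\Omega)$ surjects onto $H^1(Y,\Omega_{Y/O})/t$, so it spans $H^1(Y,\Omega_{Y/O})$.
Over the generic point, the latter surjects onto the sum of the groups $H^1(\tilde C_i,\Omega_{\tilde C_i})$ over all components of $Y$.
Hence the integrals determine the multiplicities.
\end{proof}

\section{Curve enumeration theories}

\subsection{Main definition}

\begin{definition}[Problem]
A \emph{preproblem} $\cP=(\fX/B,Z,E,f)$ consists of the following data:
\begin{itemize}
\item a formal family $\fX$ over a smooth affine variety $B$;
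\item a closed subset $Z\subseteq\cZ(X_0/B)$ of bounded degree, the supports of whose cycles cover $X_0$;
\item a vector bundle $E$ on $B$ and an element $f\in E\otimes\Sym_{\cO(B)}H^1(\fX,\Omega)$ which, viewed as a polynomial in integrals, vanishes at every point of $Z$.
\end{itemize}
It is a \emph{problem} if every arc with limit in $Z$ on which $f$ vanishes lies in $Z$.
Equivalently, the zero locus of $f$ in $M_Z$, or just in $M_Z^\flat$, is algebraic.
\end{definition}

Whenever a construction produces an $X_0$ larger than the union of the supports, we complete $\fX$ further without comment.

Problems pull back along arbitrary maps $\varphi:B'\to B$ of smooth affine varieties.
Given a vector bundle $E'$ and an element $g\in E'\otimes\Sym H^1(\fX,\Omega)$, the \emph{stabilization} of $\cP$ by $g$ is defined over the total space of $E'$.
Its equations are $(f,g-y)$, where $y$ is the tautological section, and its set of cycles is the graph of $g$ over $Z$, which we identify with $Z$.
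Stabilizing by the classes of Lemma \ref{separation} makes $Z\to B$ injective.
This is the graph trick of \cite{Pardon}.

\begin{definition}[Curve enumeration theory]\label{theorydef}
A \emph{theory} assigns to each problem a class $V(\cP)\in A_*(Z)$ which is unchanged by stabilization and satisfies $V(\varphi^*\cP)=\varphi^!V(\cP)$, where $\varphi^!$ is the refined Gysin map.
When $n=3$, it has \emph{virtual codimension} $i$ if it has dimension $\dim B-\rk E+k-i$ on cycles of Chern number $k$.
\end{definition}

A \emph{comparison map} $A_*(Z')\to A_*(Z)$ from $\cP'$ to $\cP$ is a composite of these Gysin maps, inverses of invertible ones, and identifications coming from stabilization.
It sends $V(\cP')$ to $V(\cP)$ for every theory.
For polarized problems we require polarizations to match, so that the same holds for the classes of Definition \ref{gwdef}.

\subsection{Enumerative invariants}\label{gwsec}

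We use two standard facts.
A derived stack which has deformation theory and whose truncation is Deligne--Mumford is itself Deligne--Mumford \cite[Appendix C]{TV}.
A quasi-smooth derived Deligne--Mumford stack over $B$ has a virtual class, and this class commutes with $\varphi^!$ \cite{BF,Khan}.

Consider the tuples of Definition \ref{gwdef} with target $\fX$, completed along those whose cycle lies in $Z$.
They form a formal derived mapping stack, on which $f$ is defined by giving the integral over $D_i$ the weight $m_i$.
Let $M_{\tau,\nu}(\cP)$ be the derived zero locus of $f$.
It is algebraic because $\cP$ is a problem.
It is also quasi-smooth, proper over $B$, compatible with pullback, and unchanged by stabilization.
The conormal sheaf of the diagonal of $X_j$ is a quotient of $\Omega|_{X_j}$, so $\Delta_{ab}$ is defined as a virtual pullback \cite{Manolache}.
Explicitly, it sends the class of a variety $Y$ to the codimension $n$ part of $c(T)\cap s(Y_\Delta,Y)$, where $Y_\Delta$ is the locus $\ev_a=\ev_b$.
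Thus Definition \ref{gwdef} makes sense for polarized problems and satisfies both axioms.

The next lemma supplies examples and is not used in the proofs of Theorems \ref{main} and \ref{local}.

\begin{lemma}\label{ptlemma}
For $n=3$, the virtual class of stable pairs of a given Euler characteristic, capped with any polynomial in the Chern classes of the virtual tangent bundle, defines a theory.
\end{lemma}

\begin{proof}
A pure sheaf with cycle in $Z$ is killed by $\cI^d$.
So, as for $M_Z$, the spaces of stable pairs on the $X_j$ define a noetherian formal scheme $P_Z$.
For a pair $I^\bullet=[\cO\to F]$, let $K=R\mathcal Hom(I^\bullet,I^\bullet)_0$.
This perfect complex is supported on the curve and has no cohomology sheaves in degrees $\leq0$ \cite[\S1]{PT}.
As it is self-dual, it has none in degrees $>2$, and $\mathcal H^2(K)$ has finite support.
Hence $R\Gamma(K)$ is finite-dimensional and lies in degrees $1$ and $2$.

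Nilpotent deformations of $I^\bullet$ with trivial determinant are the same as deformations of the pair \cite[Theorem 2.7]{PT}.
This statement is local on the threefold, and such a deformation is canonically trivial off the curve, so it holds on $\fX$.
Completing the derived stack of perfect complexes with trivialized determinant \cite{STV} along $P_Z$ therefore gives a derived structure on $P_Z$ with relative tangent complex $R\Gamma(K)[1]$.

The Atiyah class of $I^\bullet$ takes values in $K\otimes\Omega[1]$, so $\ch_2(I^\bullet)$ is a class in $H^2(\Omega^2)$ with supports on the curve.
We define $\int\eta$ by applying the trace map $H^3_{X_0}(\fX,\Omega^3)\to\cO(B)$ of \cite{NS}, base changed to $P_Z$, to $-\eta\cup\ch_2(I^\bullet)$.
Since $-\ch_2(I^\bullet)$ is the fundamental class of the cycle of $F$, this agrees on arcs with the previous integral.
The derived zero locus of $f$ is therefore algebraic.
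It is quasi-smooth and proper over $B$, and it is compatible with pullback and stabilization.
\end{proof}

\subsection{Algebraic families}

\begin{proposition}\label{graph}
Let $X\to B$ be a smooth quasi-projective family of $n$-folds over a smooth quasi-projective base, and let $Z\subseteq\cZ(X/B)$ be an open subset of bounded degree.
There is a problem whose set of cycles is an affine model of $Z$ and whose Gromov--Witten and stable pairs classes are the pullbacks of the usual ones.
\end{proposition}

\begin{proof}
Embed $X$ in $B\times\PP^N$ and treat each degree separately.
Chow forms embed $Z$ as a closed subset of an open set $P_0\subseteq B\times\PP^M$.
Put $P=P_0^\aff$ and $Z^\aff=Z\times_{P_0}P$.
Let $\fX\to P$ be the completion of $X\times_BP$ along the cycles $z_p$ for $p\in Z^\aff$, and let $E$ be the pullback of $T\PP^M$.
We claim that there is a polynomial in integrals $f(z,p)\in E$ which vanishes at each $(z_p,p)$, and whose derivative in $p$ at such a point is minus the natural surjection $T_{P/B}\to E$.

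We first work locally on $P$.
For general linear forms $H,H',H''$, the Chow form $F_z$ satisfies
\[
\frac{F_z(H,H')}{F_z(H,H'')}=\prod_{x\in z\cap H}\frac{H'}{H''}(x).
\]
By Newton's identities this is a polynomial in the sums $\sum_{x\in z\cap H}(H'/H'')^j(x)$.
These are, up to sign, the integrals of the \v Cech cocycles $(H'/H'')^jd\log(H/H'')$.
Evaluations at general pairs of linear forms give homogeneous coordinates on $\PP^M$, so there are affine coordinates $w_i$ on $\PP^M$ for which each $w_i(z)$ is a polynomial in integrals.
Thus $\sum_i(w_i(z)-w_i(p))\,\partial/\partial w_i$ is a solution over a principal open set $\{h\ne0\}$.

The required conditions involve only the restrictions of our cohomology classes to $X_1$.
After multiplication by a power of $h$, these restrictions extend over $P$, and they then lift to $\fX$.
So we can combine the local solutions using a partition of unity whose terms are divisible by high powers of the functions $h$.
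This proves the claim.

Let $M$ be any of the derived moduli stacks attached to $X/B$ and $Z$.
The zero locus of $f$ in the completion of $M\times_BP$ is formally smooth over $M$, of the same relative dimension as $P\to P_0$.
Over $M_\red$ it contains the affine space bundle $M_\red\times_{P_0}P$, and hence equals it.
The zero locus is therefore algebraic and smooth over $M$, and its virtual class is the pullback of $[M]^\vir$.
\end{proof}

For a general theory we use this problem to define $V(X/B)\in A_*(Z)$.
Theorem \ref{main}, applied to two such problems at once, shows that the result is independent of choices.

\section{Generic transversality}

\subsection{Regularity}

\begin{definition}[Regular]\label{regular}
Let $z\in Z$ lie over $b\in B$.
Let $\iota:C\to\fX_b$ be a map from a projective curve, possibly non-reduced, and fix a map from a nodal curve to $C$ whose composite with $\iota$ represents $z$.
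We call $\iota$ \emph{regular} if:
\begin{itemize}
\item[(i)] the Kodaira--Spencer map $T_bB\to H^1(C,\iota^*T)$ is surjective;
\item[(ii)] the derivative of $f$ maps the first order deformations of $(b,\iota)$, with $C$ fixed, onto $E_b$.
\end{itemize}
A problem is \emph{regular} if the inclusion of $|z|$ is regular for every $z\in Z$.
\end{definition}

Regularity says that the space of pairs $(b,\iota)$ with $f=0$ is unobstructed.
It passes from $|z|$ to every partial normalization of $|z|$, since the induced map on $H^1$ is surjective and deformations pull back.
It is preserved by stabilization and by smooth base change.

\subsection{Algebraization and approximation}

The following theorem both makes problems regular and turns preproblems into problems.

\begin{theorem}[Generic transversality]\label{transversality}
Let $\cP$ be a polarized preproblem whose restriction to a smooth closed subvariety $B_0\subseteq B$ is a problem.
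After replacing $\cP$ by a stabilization, and $B_0$ by its inverse image, there is a regular polarized problem $\cP'$ with the following properties.
\begin{itemize}
\item[(a)] There are compatible closed embeddings $B_Z\subseteq B'$ and $X_0\subseteq\fX'$, respecting polarizations, which identify $Z$ with the part of $Z'$ over $B_Z$.
\item[(b)] Compatibly with (a), the pullback of $\cP$ to an \'etale neighborhood of $B_0\cap B_Z$ in $B_0$ is the restriction of $\cP'$ to a closed subvariety of $B'$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $d$ and $c$ be as in Lemma \ref{bounded}, and put $s=2d+c$.

\emph{Step 1: adding parameters.}
Choose $\xi_1,\ldots,\xi_a\in H^1(\fX,T)$ which generate the finite $\cO(B)$-module $H^1(X_s,T)$.
They define a formal family over the first order neighborhood of $B$ in $B\times\AA^a$.
Extend it over $B\times\AA^a$ by Lemma \ref{thicken} with $W=\varnothing$, and lift $f$ by right exactness.
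Then pull back to the total space of $E$ and replace $f$ by $f-y$, keeping the same $Z$.
Every curve in a fiber of $X_s$ which carries a cycle of $Z$ is now regular: the $\xi_i$ give (i), and the variables $y$ give (ii).

\emph{Step 2: stabilizing.}
Stabilize by the classes of Lemma \ref{separation}.
This preserves the conclusion of Step 1.
An arc in $B_Z$ lifts to $Z$, so that lemma now gives:
\begin{equation}\label{isolated}
\text{an arc over $B_Z$ with limit in $Z$ on which $f$ vanishes lies in $Z$.}
\end{equation}
Our new preproblem restricts, over a closed subvariety containing $B_Z$, to a stabilization of the original one.
We rename it $\cP$, and we will construct $\cP'$ over an \'etale neighborhood $B'$ of $B_Z$ in $B$.
To \emph{shrink} $B'$ means to pass to a further \'etale neighborhood.

\emph{Step 3: algebraization.}
Write $B=\Spec R$, let $I$ be the ideal of $B_Z$, and let $\hat R$ be the $I$-adic completion.
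By \eqref{isolated}, the zero locus of $f$ in $M_Z^\flat$ is proper and adic over $\Spf\hat R$.
Its restriction to $B_0$ is algebraic by hypothesis.
Let $Y\subseteq\fX$ be the image of its universal curve, and let $Y_j$ be the $j$th infinitesimal neighborhood of $Y$, where $j=2s+1$.
By Lemma \ref{image}, $Y_j$ is $I$-adic, and $Y_j|_{B_0}$ is killed by a power of $I$.
By \cite[III, \S\S4--5]{EGA}, the pair $Y\subseteq Y_j$ algebraizes to a pair of projective $\hat R$-schemes, together with $L$ and the classes occurring in $f$.
These data have two properties.
\begin{itemize}
\item[(A)] Zariski locally, $Y_j$ is the $j$th neighborhood of $Y$ in a smooth scheme of relative dimension $n$.
\item[(B)] Consider stable maps of degree $\leq d$, with connected components of genus $\leq c+1$, satisfying $f=0$.
The stacks of such maps to $Y$ and to $Y_j$ agree near the inverse image of $Z$.
\end{itemize}
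For (A), note that every closed point of $Y_j$ lies in $X_0$.
Embed a neighborhood of it in an \'etale $\AA^n_{\hat R}$-scheme as in Lemma \ref{thicken}.
This scheme has the same complete local ring as $\fX$, and the required equality of ideals holds there.
For (B), the completions of the two stacks along the inverse image of $Z$ agree by the definition of $Y$.

\emph{Step 4: approximation.}
By Artin approximation \cite[Tag 0AH5]{Stacks}, a solution in $\hat R$ of finitely many polynomial equations over $R$ is congruent, modulo any given $I^e$, to a solution over an \'etale neighborhood of $B_Z$.
Our data, together with charts witnessing (A) and an open substack witnessing (B), are finitely presented.
We thus obtain $(Y'\subseteq Y'_j,L',f')$ over some $B'$, satisfying (A) and (B) and agreeing with the original data modulo $I^e$.

Take $e>j$ so large that $I^{e-1}$ kills $Y_j|_{B_0}$.
By Nakayama's lemma, $Y'_j|_{B_0}=Y_j|_{B_0}$ after shrinking $B'$.
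Lemma \ref{thicken} now embeds $Y'_j\cup\fX|_{B_0}$ in a formal family $\fX'\to B'$.
The classes occurring in $f'$ on $Y'_j$ and in $f$ on $\fX|_{B_0}$ agree on the intersection.
By Mayer--Vietoris and right exactness they have common lifts to $\fX'$, and these define $f'$ on $\fX'$.
By (A) and the uniqueness of charts, $Y'_j$ is the $j$th neighborhood of $Y'$ in $\fX'$.
Likewise, $X_j$ is the $j$th neighborhood of $X_0$ in $\fX'$.

\emph{Step 5: the result is a problem.}
The cycles of degree $\leq d$ in $\cZ(Y'/B')$ on which $f'$ vanishes form a scheme finite over $B'$.
By \eqref{isolated}, $Z$ is open and closed in its restriction to $B_Z$.
After shrinking $B'$, the corresponding idempotent lifts and defines $Z'$.
Properties (a) and (b) hold by construction.

The Hilbert scheme of curves in $Y'_j$ of degree $\leq d$ with $\chi<-c$ is projective over $B'$ and empty over $B_Z$.
After shrinking it is empty, so Lemma \ref{bounded} holds for $\fX'$ with the same $c$.
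By properness we may also assume that (B) holds along the whole inverse image of $Z'$.
In the zero locus of $f'$ in $M_{Z'}^\flat$, let $J$ be the ideal of the maps which land in $Y'$.
It is an ideal of definition.
Maps parameterized by $V(J^2)$ land in $Y'_j$, so (B) gives $J=J^2$.
Hence $J=0$, and $\cP'$ is a problem.

\emph{Step 6: the result is regular.}
The non-regular locus in $Z'$ is constructible, by generic flatness of supports and their normalizations.
It suffices to show that its closure misses $Z$, as we can then shrink $B'$.
So consider an arc in $Z'$ with limit in $Z$, and let $C_O$ be the flat closure of its support.
The special fiber $C$ has degree $\leq d$ and $\chi(\cO_C)\leq d$, so it lies in $X_s$.
First order deformations of $C\to\fX$ land in $X_{2s+1}$, where $\cP$ and $\cP'$ agree.
Hence $C$ is regular for $\cP'$ by Step 1.

The fiber of the Kodaira--Spencer map $TB'\otimes O\to R\Gamma(C_O,T)[1]$ is a perfect complex in degrees $0$ and $1$.
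At either point of $\Spec O$, its $H^1$ is the cokernel in (i) and its $H^0$ is the space of deformations in (ii).
By Nakayama's lemma, first (i) and then (ii) pass from the special point to the generic point.
\end{proof}

\section{Generation by Gromov--Witten theories}

\subsection{The complexity filtration}

Let $z=\sum_{i=1}^rm_iC_i$ have support $C$, and let $g_i$ be the genus of $\tilde C_i$.
Put $\delta=\operatorname{length}(\cO_{\tilde C}/\cO_C)$ and $\epsilon=\chi(\Omega_C)$.
The \emph{complexity} of $z$ is
\[
\kappa(z)=\Bigl(\sum m_i,\ -r,\ -\sum g_i,\ \delta,\ \epsilon\Bigr),
\]
ordered lexicographically.
Let $\mu(z)$ denote its first two entries, and put $p(z)=-\chi(\cO_C)=\sum(g_i-1)+\delta$.
For a type $\tau$ put $|\tau|=(\sum m_i,-r,-\sum g_i)$.

The \emph{height} of a non-empty preproblem is the triple $(\mu,p,\kappa)$, ordered lexicographically.
Here $\mu$ and $\kappa$ are the largest values attained on $Z$, and $p$ is the largest value of $p(z)$ among cycles with $\mu(z)=\mu$.
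We write $Z_\kappa\subseteq Z$ for the cycles of maximal complexity.

\begin{lemma}\label{complexity}
\leavevmode
\begin{itemize}
\item[(a)] If $z$ is the cycle of an unmarked tuple $(u_i)$ of type $\tau$, then the triple of first entries of $\kappa(z)$ is at least $|\tau|$.
Equality holds only if the $u_i$ are the normalizations of the distinct components of $z$.
\item[(b)] The function $\kappa$ is upper semi-continuous, and so is $p$ on each level set of $\mu$.
\item[(c)] Heights are well-ordered, and in Theorem \ref{transversality} we may take $\cP'$ of the same height as $\cP$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The first entry is at least $\sum m_i$, with equality only if each $u_{i*}[D_i]$ is reduced and irreducible.
In that case $z$ has at most $r$ components.
If it has exactly $r$, their geometric genera are at most $g_i$.
If these are equalities too, all contracted components form rational trees, which stability excludes.

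(b) These functions are constructible, so it suffices to consider an arc.
For the first three entries, apply (a) to the stable limit of the normalizations.
If $\mu$ is constant, the flat limit of the supports is generically reduced.
So $p$ can only increase, and it is constant exactly when this limit is reduced.
This also treats $\delta$.
In a flat family of reduced curves, $\epsilon$ is upper semi-continuous because the Hilbert polynomial of $\Omega_C$ is.

(c) The values of $\mu$ are well-ordered, and $p\geq-r$.
Given $\mu$ and $p$, there are finitely many choices of the $g_i$ and $\delta$.
There are then finitely many values of $\epsilon$, since the curves in question form a bounded family (Section \ref{pinchsec}).
Finally, by (b), the cycles satisfying the bounds imposed by a given height form an open subset of $Z'$ containing $Z$, so we can shrink $B'$.
\end{proof}

\subsection{Pinching}\label{pinchsec}

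Fix a type $\tau$ and integers $\delta$ and $\epsilon$.
Let $\cM=\prod\cM_{g_i}$ be the product of the stacks of smooth curves, and let $\tilde C\to\cM$ be the disjoint union of the universal curves.
We write $\tilde C^\nu_Y$ for its $\nu$th fiber power over any $Y\to\cM$.

We define stacks $G_j$ carrying flat families of reduced curves $C_j$ with normalization $\tilde C$.
Start with $G_0=\prod\cM_{g_i,1}$ and $C_0=\tilde C$.
Over $\tilde C^2_{G_j}$ the curve $C_j$ has two sections $p_j$ and $q_j$.
Let $G_{j+1}\to\tilde C^2_{G_j}$ be the projective scheme of invertible quotients $\Lambda_j$ of $q_j^*\cI_{p_j}$, where $\cI_{p_j}\subseteq\cO_{C_j}$ is the ideal of $p_j$.
The kernel of $\cI_{p_j}\to q_{j*}\Lambda_j$ defines a flat subscheme $\zeta\subseteq C_j$ of length two.
It contains $p_j$ and $q_j$, and $\cO_\zeta=\cO\oplus\Lambda_j$.
Let $C_{j+1}$ be the pushout which pinches $\zeta$ to a point \cite{Ferrand}.
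Since $\cO_{C_j}/\cO_{C_{j+1}}=\Lambda_j$, this family is flat and commutes with base change.
It is also locally projective.

A minimal finite birational extension of reduced curves is a pinching of this kind \cite{FO}.
Hence every reduced curve with the given $g_i$ and $\delta$ is a fiber of $C=C_\delta$.
Let $G$ be a projective resolution of the reduced closed substack of $G_\delta$ on which $\chi(\Omega_C)\geq\epsilon$, taking $G=G_0$ for smooth curves.
It is the quotient of a smooth quasi-projective variety by a linearized action of a linear algebraic group.
Let $G^\circ\subseteq G$ be the open substack on which $\chi(\Omega_C)=\epsilon$.
The sheaf $\Omega_C$ is flat over $G^\circ$, having locally constant Hilbert polynomial.

Now let $\cP$ be a regular polarized problem with maximal complexity $\kappa=(|\tau|,\delta,\epsilon)$.
Let $S\subseteq M_{\tau,0}(\cP)$ be the part with given degrees $\bd=(d_i)$.
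By Lemma \ref{complexity}(a), its points are normalization maps.
By regularity, $S$ is therefore a scheme, smooth over $\cM$ and of the expected dimension.
Let $\Sigma\subseteq S\times_\cM G$ be the closed subscheme on which the map descends to $C$.
By maximality of $\kappa$, the descended map is an embedding and $\Sigma$ lies over $G^\circ$.
As $(\tau,\bd)$ varies, finitely many $\Sigma$ are non-empty, and their union maps properly onto $Z_\kappa$.

\begin{lemma}\label{doublepoint}
The scheme $\Sigma$ is smooth over $G^\circ$ and has codimension $n\delta$ in $S\times_\cM G$.
Its class is
\[
[\Sigma]=\prod_{j=0}^{\delta-1}\Bigl(\Delta_{p_jq_j}-c_n(T|_{p_j})+c_n(T|_{p_j}\otimes\Lambda_j)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $S_j\subseteq S\times_\cM G$ be the locus on which the map $u$ descends to $C_j$.
It is the space of maps $C_j\to\fX$ with $f=0$.
By regularity it is smooth over $G$ of relative dimension $\dim B-\rk E+\chi(C_j,u^*T)$.
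So $S_{j+1}\subseteq S_j$ has codimension $n$, and it suffices to show that its class is the $j$th factor.

Evaluation at $q_j$ gives a map $\sigma:\Lambda_j\to\cO$.
For local coordinates $x_a$ on $\fX$, write $u^*x_a|_\zeta=x_a(p_j)+s_a$ with $s_a\in\Lambda_j$.
Then $S_{j+1}$ is cut out by the $s_a$, while the locus $u(p_j)=u(q_j)$ is cut out by the $\sigma(s_a)$.
Over a component of $G$ on which $\sigma=0$, the $s_a$ form a section of $T\otimes\Lambda_j$ and $\Delta_{p_jq_j}=c_n(T)$, as required.
Otherwise $\sigma$ defines a Cartier divisor $D$ with $\Lambda_j=\cO(-D)$, and $S_{j+1}$ is residual to $D$.
The residual intersection formula \cite[\S9.2]{Fulton} then gives
\[
\Delta_{p_jq_j}=[S_{j+1}]+\Bigl\{c(T)\frac D{1+D}\Bigr\}_n=[S_{j+1}]+c_n(T)-c_n(T\otimes\Lambda_j).\qedhere
\]
\end{proof}

Call a class on $\Sigma$ \emph{tautological} if it is a linear combination of pushforwards from the spaces $\tilde C^\nu_\Sigma$ of products $\omega\cdot\gamma$.
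Here $\omega\in A^*(\tilde C^\nu_G)$, and $\gamma$ is a monomial in the Chern classes of $T$ and $L$ at the $\nu$ points.

\begin{lemma}\label{tautgw}
The pushforward to $Z$ of a tautological class is the value on $\cP$ of a linear combination of Gromov--Witten theories.
\end{lemma}

\begin{proof}
Put $H=\tilde C^{\nu+2\delta}_{G_0}$.
Recording the points $p_j$ and $q_j$ defines a projective map $\tilde C^\nu_G\to H$.
Expand $[\Sigma]$ by Lemma \ref{doublepoint}, and push $\omega$ and the classes $c_1(\Lambda_j)$ forward along this map.
This commutes with the flat base change $S\to\cM$.
We are left with classes $\omega'\cdot\gamma'$ on $S\times_\cM H$, where $\omega'\in A^*(H)$ and $\gamma'$ is a monomial in diagonals and in Chern classes of $T$ and $L$.

Each component of $H$ is a product $\prod\cC_{g_i}^{\nu_i}$ of fiber powers of universal curves, with all $\nu_i\geq1$.
The degree $\bd$ part of $M_{\tau,(\nu_i)}(\cP)$ is the associated relative Fulton--MacPherson space over $S$.
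It is smooth of the expected dimension and maps birationally onto the corresponding part of $S\times_\cM H$, so we may pull our class back to it.

It remains to see that $\omega'$ becomes an insertion allowed by Definition \ref{gwdef}.
A factor $\cC_0^{\nu_i}$ is an iterated $\PP^1$-bundle over $B(\GG_a\rtimes\GG_m)$.
The Chow ring of $H$ is thus generated by the cotangent classes and by classes pulled back from the product of the factors of positive genus.
The cotangent classes pull back to the $\bar\psi_a$.
The other classes pull back to the rational tails locus in $\prod_{g_i>0}\Mbar_{g_i,\nu_i}$, which is open, so they extend to the whole product.
\end{proof}

\subsection{Quot schemes}

\begin{lemma}\label{quot}
Let $Q\to G$ be a smooth separated scheme, and let $\cF$ be a coherent sheaf on $C_Q$ which is flat over $Q$.
Let $U$ be an open subset of the relative Quot scheme of length $\ell$ quotients of $\cF$, on which the universal subsheaf $\cK$ is locally free of rank $a$.
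Then $U$ is smooth over $Q$.
Moreover, $A^*(\tilde C^\nu_U)$ is spanned by pushforwards from $\tilde C^{\nu+\ell}_U$ of products of classes in $A^*(\tilde C_Q^{\nu+\ell})$ with Chern classes of $\cK$ at the last $\ell$ points.
\end{lemma}

\begin{proof}
The obstruction space is $H^1$ of a sheaf of finite length, so $U\to Q$ is smooth of relative dimension $a\ell$.
Replacing $Q$ by $\tilde C^\nu_Q$, we may assume $\nu=0$.

Start with $F_0=Q$ and $\cK_0=\cF$.
Over $\tilde C_{F_{i-1}}$ there is a section $x_i$ of $C$.
Let $F_i$ be the scheme of invertible quotients $\lambda_i$ of $x_i^*\cK_{i-1}$, and put $\cK_i=\ker(\cK_{i-1}\to x_{i*}\lambda_i)$.
Then $F=F_\ell$ is projective over $\tilde C^\ell_Q$ and surjects onto the Quot scheme.
Let $F_U\subseteq F$ be the inverse image of $U$.
Every class $\alpha\in A_*(U)$ is the pushforward of $\beta|_{F_U}$ for some $\beta\in A_*(F)$.

On $U\times_QF$, the map $\cK\to\cF/\cK_\ell$ is a section of a vector bundle of rank $a\ell$, which is filtered with graded pieces $x_i^*\cK^\vee\otimes\lambda_i$.
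Its zero scheme is the graph of $F_U\to U$.
This graph is a section over $F_U$ of the smooth map $U\times_QF\to F$, so it is regularly embedded of codimension $a\ell$.
Therefore
\[
\alpha=\mathrm{pr}_{U*}\Bigl(\prod_ic_a(x_i^*\cK^\vee\otimes\lambda_i)\cap\mathrm{pr}_F^*\beta\Bigr).
\]
Expand the product, and push $\beta$ and the classes $c_1(\lambda_i)$ forward along $F\to\tilde C^\ell_Q$.
\end{proof}

\subsection{Gluing in a model family}

\begin{proposition}\label{gluing}
Let $\cP$ be a non-empty regular polarized problem.
After replacing $L$ by a power, there is a regular polarized problem $\cP'$ of the same height and a comparison map $\rho:A_*(Z')\to A_*(Z)$ such that, for each $(\tau,\bd)$ as above:
\begin{itemize}
\item[(a)] $\rho$ sends the pushforward of any class on $\Sigma'$ to the pushforward of a tautological class on $\Sigma$;
\item[(b)] if $\delta=0$, then $\rho$ sends the pushforward of the class of any component of $S'$ either to that of $[S]$ or to zero.
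\end{itemize}
\end{proposition}

\begin{proof}
We treat all $(\tau,\bd)$ with $\Sigma\ne\varnothing$ at once, by taking disjoint unions.
Stabilizing by a complement of $E$, we may assume that $E$ is trivial.

\emph{Step 1: the model family.}
By the construction of Totaro and Edidin--Graham \cite{EG}, some vector bundle over $G^\circ$ has an open subset $Q$ which is a quasi-projective scheme and whose complement has fiberwise codimension $>\dim\Sigma^\aff$.
A general section of this bundle lifts $\Sigma^\aff\to G^\circ$ to $Q$.
Let $U\to Q$ parameterize pairs of locally free subsheaves of finite colength
\[
L^{-1}\subseteq\cO_C,\qquad\cE\subseteq\Omega_C\oplus L^{\oplus(n-1)},
\]
such that $\cE\to\Omega_C$ is surjective and such that $L$ and $\cE$ have degrees $d_i$ and $-k_i$ on $\tilde C_i$.

The map $\Sigma^\aff\to Q$ lifts to $U$, with $L$ the polarization and $\cE=\Omega|_C$, once we replace the polarization by a high power.
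To see this, choose a general section of $L$ and a general map $\Omega|_C\to L^{\oplus(n-1)}$ over $\Sigma^\aff$.
For a high power, their values can be prescribed at any $\dim\Sigma^\aff+1$ smooth points of a fiber.
So the resulting maps $L^{-1}\to\cO_C$ and $\cE\to\Omega_C\oplus L^{\oplus(n-1)}$ are generically bijective on every component of every fiber.
They are then injective with flat cokernels.

By two applications of Lemma \ref{quot}, $U$ is smooth and
\begin{equation}\label{model}
\text{every class on $U$ pulls back to a tautological class in }A^*(\Sigma^\aff)=A^*(\Sigma).
\end{equation}
Here we also use that $A^*(\tilde C^\nu_G)\to A^*(\tilde C^\nu_Q)$ is surjective.

\emph{Step 2: thickening the model curves.}
Over $U$, define a first order thickening $W$ of $C$ as in Bayer--Eisenbud \cite{BE}:
\[
\cO_W=\{(g,e)\in\cO_C\oplus\cE:e\text{ maps to }dg\},\qquad(g,e)(g',e')=(gg',ge'+g'e).
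\]
Its formation commutes with base change because $\Omega_C$ is flat.
The derivation $(g,e)\mapsto e$ identifies $\Omega_W|_C$ with $\cE$, so the fibers of $W$ have embedding dimension $n$.
Over $\Sigma^\aff$, the map $g\mapsto(g,dg)$ is a surjection from the structure sheaf of $\fX\times_B\Sigma^\aff$ onto $\cO_W$, by the conormal sequence.

\emph{Step 3: gluing.}
Embed $\Sigma^\aff$ in some $\AA^M$ and lift its map to $U$ to $U^\aff$.
It then becomes a closed subscheme of both
\[
B_1=B\times\AA^M\qquad\text{and}\qquad U_1=U^\aff\times\AA^M.
\]
Glue $B_1$ and $U_1$ along it, and embed the resulting affine scheme in an affine space $B_2$.
By Step 2, we can glue $\fX\times\AA^M$ to $W_{U_1}$ along $W_{\Sigma^\aff}$.
The polarizations glue as well.
Lemma \ref{thicken} thickens the union to a formal family over $B_2$.

Let $Z_2$ be the union of $Z\times\AA^M$ and the family of cycles $\sum m_i[\tilde C_i]$ over $U_1$.
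Lift $f$ to the new family.
Its value on the cycles over $U_1$ is a regular function which vanishes on $\Sigma^\aff$.
Extend this function by zero over $B_1$, then arbitrarily over $B_2$, and subtract it from $f$.
We obtain a preproblem of the same height as $\cP$, whose restriction to $B_1$ is the pullback of $\cP$.
Apply Theorem \ref{transversality} relative to $B_1$, and Lemma \ref{complexity}(c), to obtain $\cP'$.
Part (b) of that theorem gives the comparison map $\rho$.

\emph{Step 4: comparison.}
Restricting $\Sigma'$ to the subvariety in Theorem \ref{transversality}(b) gives $\Sigma\times\AA^M$.
Both schemes are smooth of the expected dimension by Lemma \ref{doublepoint}, so there is no excess intersection.
On classes pushed forward from $\Sigma'$, the map $\rho$ is thus computed by ordinary pullback along $\Sigma\times\AA^M\to\Sigma'$.
In particular it is zero when $\Sigma$ is empty.

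By Theorem \ref{transversality}(a), the model curves define a map $U_1\to\Sigma'$.
By construction, the two composites
\[
\Sigma^\aff\to\Sigma\times\AA^M\to\Sigma'\qquad\text{and}\qquad\Sigma^\aff\to U_1\to\Sigma'
\]
agree.
The first arrow on the left is an isomorphism on Chow rings, so (a) follows from \eqref{model}.

If $\delta=0$, then $U$ is irreducible for each $(\tau,\bd)$, since Quot schemes of finite quotients of a vector bundle on a smooth connected curve are irreducible.
All of $S\times\AA^M$ therefore lies in one component of $S'$.
The same transversality argument, applied to $S$ and $S'$, gives (b).
\end{proof}

\subsection{Proof of generation}

\begin{proof}[Proof of Theorem \ref{main}]
Taking a disjoint union, we may assume that there is a single problem $\cP$.
We argue by induction on its height, the empty problem being trivial.
Replacing $L$ by a power does not change the span of the Gromov--Witten theories.
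By Theorem \ref{transversality} with $B_0=B$, and Lemma \ref{complexity}(c), we may assume that $\cP$ is regular.

Take $\cP'$ and $\rho$ from Proposition \ref{gluing}, and stabilize so that $Z'\to B'$ is injective.
Pull $\cP'$ back to an affine model of the complement of the image of the closed set $Z'_\kappa$.
This gives a problem of smaller height, on which $V$ agrees with some combination $W$ of Gromov--Witten theories.
Thus $V(\cP')-W(\cP')$ vanishes on $Z'\setminus Z'_\kappa$.
By excision it comes from $A_*(Z'_\kappa)$, and hence from the spaces $\Sigma'$, which map properly onto $Z'_\kappa$.
Applying $\rho$, we see that $V(\cP)-W(\cP)$ is a sum of pushforwards of tautological classes.
Lemma \ref{tautgw} completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{numerical}]
Apply Theorem \ref{main} to the problems of Proposition \ref{graph} for $X$ and $X'$ together.
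This reduces us to the case of a Gromov--Witten theory.
A primary insertion $\gamma$ pulls back from the Chow variety to $\sum m_i\pi_{i*}\ev^*\gamma$, where $\pi_i$ is the $i$th universal curve.
Now take K\"unneth decompositions of the diagonals and of the class on $\prod\Mbar_{g_i,\nu_i}$.
The invariant becomes the same polynomial in Gromov--Witten invariants for $X$ and for $X'$.
\end{proof}

\section{Generation by local curves}\label{localsec}

In this section $n=3$.
Admissibility is an open condition on cycles, since a multiple component specializes to a sum of multiple components.
After shrinking, all the constructions above therefore preserve admissible problems.

\subsection{Local curve problems}

The following is the algebraic form of the equivariant local curve elements of \cite[\S4.3]{Pardon}.
Let $\tau$ be non-deficient, and put $k=\sum m_ik_i=\sum k_i$.
Fix rank two bundles $N_i$ of degree $k_i+2g_i-2$ on smooth curves $C_i$ of genus $g_i$.
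Put $N=\bigsqcup N_i$ and $z_0=\sum m_iC_i$, and let $\GG_m$ scale the fibers.

Apply Lemma \ref{separation} to the completion of $N$ and to $Z=\{z_0\}$.
We may choose the classes homogeneous, since homogeneous classes span a dense subspace and ideals are closed.
Those of weight zero have constant integrals.
The others, say $\eta_1,\ldots,\eta_e$ of weights $w_a>0$, vanish on $z_0$ and so define a problem.
Repeating some of them, we may assume $e\geq k$.
Twist $N$ by $\cO(1)$ over an affine model of $\PP^{e-k}$.
This gives a problem $\cL_\tau$ with $E=\bigoplus\cO(w_a)$.
For $V$ of virtual codimension zero, define
\[
V(x_\tau)=\Bigl(\prod w_a\Bigr)^{-1}V(\cL_\tau)\in A^{e-k}(\PP^{e-k})=\QQ.
\]
For stable maps and stable pairs, virtual localization \cite{GP} identifies this number with the equivariant residue invariant of $N$, with the equivariant parameter set to $1$.

\begin{lemma}\label{triangular}
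For unordered non-deficient types, $\GW_\tau(x_{\tau'})=0$ unless $|\tau'|>|\tau|$ or $\tau'=\tau$.
Moreover $\GW_\tau(x_\tau)\ne0$.
\end{lemma}

\begin{proof}
The vanishing is Lemma \ref{complexity}(a).
By the same lemma, the moduli space computing $\GW_\tau(x_\tau)$ consists of one copy of $\prod H^0(N_i)$, with obstruction space $\bigoplus H^1(N_i)$, for each symmetry of $\tau$.
All weights equal one, so each copy contributes $1$.
\end{proof}

\subsection{Free generation}

\begin{proof}[Proof of Theorem \ref{local}]
We claim that every admissible problem $\cP$ has a finite set $\Theta$ of non-deficient types with the following property.
We have $V(\cP)=0$ whenever $V$ has negative virtual codimension, or has virtual codimension zero and satisfies $V(x_\tau)=0$ for all $\tau\in\Theta$.

We again use induction on the height.
Polarize $\cP$.
If $\delta=0$, then for each non-deficient $(\tau,\bd)$ occurring in $Z_\kappa$, add to $\cP$ a copy of $\cL_\tau$ polarized with degrees $\bd$, and put $\tau$ in $\Theta$.
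This does not change the height.
Now construct $\cP'$ as in the proof of Theorem \ref{main}.
After enlarging $\Theta$, the induction hypothesis shows that $V(\cP')$ comes from $A_*(Z'_\kappa)$.

The set $Z'_\kappa$ is covered by the images of the smooth schemes $S'$, and
\[
\dim S'=\dim B'-\rk E'+\sum k_i\leq\dim B'-\rk E'+\sum m_ik_i.
\]
Equality holds only if $\tau$ is non-deficient.
The maps in $S'$ which are not embeddings have positive codimension.
Indeed, the first pinching adds two parameters and imposes three conditions (Lemma \ref{doublepoint}).
So $V(\cP')=0$ unless $\delta=0$ and $V$ has virtual codimension zero.

In the remaining case, $V(\cP')$ is a combination of components of those $S'$ whose type is non-deficient.
By Proposition \ref{gluing}(b), we have $V(\cP)=\sum\lambda_{\tau,\bd}\GW_{\tau,\bd}(\cP)$, where $\GW_{\tau,\bd}$ is the degree $\bd$ part of $\GW_\tau$ and the sum is over unordered non-deficient $(\tau,\bd)$ occurring in $Z_\kappa$.
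Evaluate on each added copy of $\cL_\tau$.
As in Lemma \ref{triangular}, exactly one term contributes, with a nonzero factor.
Hence all $\lambda_{\tau,\bd}$ vanish, which proves the claim.

By Lemma \ref{triangular}, theories of virtual codimension zero can take arbitrary values on any finite set of the $x_\tau$.
Together with the claim, this gives unique classes $\mathsf e_\tau(\cP)$, almost all zero, such that $V(\cP)=\sum V(x_\tau)\mathsf e_\tau(\cP)$ for all $V$.
Uniqueness shows that each $\mathsf e_\tau$ is a theory, and that $\mathsf e_\tau(x_{\tau'})$ is $1$ for $\tau=\tau'$ and $0$ otherwise.
Hence arbitrary values $v_\tau$ are realized by the theory $\sum v_\tau\mathsf e_\tau$.
\end{proof}

\subsection{Failure for negative multiple curves}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $W$ be the Gromov--Witten theory of type $((0,2,-1),(0,1,0))$, with one marked point on each curve and with insertion $\Delta_{12}$.
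Its relative dimension is $-1+0+2-3=-2$, which is the Chern number of its cycles.
So it has virtual codimension zero.
In a connected local curve, the Chern number of every compact curve is a positive multiple of that of the zero section.
Curves of Chern numbers $-1$ and $0$ therefore never meet in a disjoint union of local curves, and $W$ vanishes on all families of these.

Now blow up a point of $\PP^1\times\PP^1$, and let $C_1+C_2$ be the reducible fiber of one ruling.
Let $X$ be the total space of a line bundle on this surface with degrees $-2$ on $C_1$ and $-1$ on $C_2$.
These curves have Chern numbers $-1$ and $0$.
The cycles of class $2[C_1]+[C_2]$ are the sums of $C_1$ and a fiber of the ruling, so they form a proper variety.

In this class, the moduli space defining $W$ is $C_1\times C_2$, with obstruction space $H^1(C_1,\cO(-2))$.
It meets the diagonal at one point, where the excess bundle is the fiber of the line bundle.
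Both of these lines have weight one under scaling.
So on the family over $\PP^2$ obtained by twisting the line bundle by $\cO(1)$, the class $W$ is a zero-cycle of degree one.
\end{proof}

\end{document}
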